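\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{resM}{M}
\newtheorem*{resLMM}{LMM}
\newtheorem*{resLM}{LM}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}

\title{Reconstructing a random scenery from the observations of a recurrent random walk in one and two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A recurrent random walk on $\Z$ or $\Z^2$ reads an i.i.d.\ scenery, and only the sequence of readings is kept. We prove that this sequence almost surely determines the scenery, up to translations and the symmetries of the walk. The result holds for two or more colours, allows independent reading errors, and covers every irreducible recurrent walk with an exponential moment. In particular, a two-colour scenery on $\Z^2$ can be reconstructed along simple random walk. We also construct a recurrent walk for which reconstruction is impossible. This answers a question of den Hollander and Steif.
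\end{abstract}

\section{Introduction}

Let $\{S_t\}$ be a random walk on $\Z^d$ with step distribution $\mu$ and $S_0=0$. Let $\{\xi(x);x\in\Z^d\}$ be an independent family of i.i.d.\ random variables, called the scenery. At time $t$ the walker sees $\xi(S_t)$, and the sums
\[
\Xi(n):=\sum_{t=0}^{n}\xi(S_t)
\]
form a random walk in random scenery. A recurrent walk keeps reading the same values, and this changes the scaling of $\Xi$. Kesten and Spitzer (1979) found self-similar limits with dependent increments on $\Z$. Bolthausen (1989) and Castell, Guillotin-Plantard and P\`ene (2013) treated the marginally recurrent cases. Franke and Saigo (2010), whose article is our starting point, treated a walk in a random environment. Their limit, like that of Kesten and Spitzer, is an integral of local time against the rescaled scenery. So the observations remember the scenery on large scales.

Do they remember all of it? This is the scenery reconstruction problem, raised in the 1980s by den Hollander and Keane and by Benjamini and Kesten; see the survey of den Hollander and Steif (2006). Let
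\[
G:=\{g\in \mathrm{GL}_d(\Z):\mu(gx)=\mu(x)\mbox{ for all }x\}.
\]
We write $\eta'\sim\eta$ if there are $g\in G$ and $z\in\Z^d$ with $\eta'(y)=\eta(gy+z)$ for all $y$. One says that \emph{reconstruction is possible} if some measurable function of the observations is almost surely equivalent to $\xi$. The path of the walk is not revealed. The following results are known for uniformly distributed colours.

\begin{resM}[Matzinger (2005)]
Reconstruction is possible for simple random walk on $\Z$ and two colours.
\end{resM}

\begin{resLMM}[L\"owe, Matzinger and Merkl (2004)]
Reconstruction is possible for an irreducible recurrent walk on $\Z$ with bounded steps, if there are more colours than possible steps.
\end{resLMM}

\begin{resLM}[L\"owe and Matzinger (2002)]
Reconstruction is possible for simple random walk on $\Z^2$, if the number of colours is sufficiently large.
\end{resLM}

\begin{remarks}
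(1) The proof of LM needs millions of colours at least; see the discussion in Matzinger, Popov and Pachon (2015). For two colours on $\Z^2$, Benjamini and Kesten (1996) showed that almost every pair of sceneries given in advance can be distinguished. Lindenstrauss (1999) constructed exceptional sceneries on $\Z$ which cannot be distinguished.

(2) On $\Z$, Lember and Matzinger treated two colours with bounded jumps; see their article of 2008 and Theorem 3.3 of the survey. Matzinger and Rolles (2003) allowed reading errors of sufficiently small probability. Hart, Machado and Matzinger (2011) treated five colours and small perturbations of simple random walk with exponential tails.

(3) Question 7 of den Hollander and Steif (2006) asks whether reconstruction is possible for every recurrent walk and every i.i.d.\ scenery. Their Question 6, a conjecture of L\"owe, Matzinger and Merkl, asks whether it suffices that a step has smaller entropy than a colour.
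\end{remarks}

We now describe our setting. Let $d\in\{1,2\}$. The scenery takes values in a finite set $\mathcal C$ of at least two colours, each of positive probability. Let $\mathcal Y$ be a finite set, and let $\kappa(c,a)$, $c\in\mathcal C$, $a\in\mathcal Y$, be a stochastic matrix with pairwise different rows. Given $\xi$ and $S$, the observations $Y_t$ are independent with distributions $\kappa(\xi(S_t),\cdot)$. The identity matrix gives $Y_t=\xi(S_t)$. We make two assumptions on the walk.

\begin{itemize}
\item[(A1)] The walk is irreducible and recurrent, and there are $\alpha\in[d,2]$ and $C<\infty$ with
\[
\sup_x\PP(S_n=x)\le Cn^{-d/\alpha}\quad\mbox{and}\quad \E|S_n|^{1/2}\le Cn^{1/(2\alpha)}\qquad\mbox{for all }n\ge1.
\]
\item[(A2)] The characteristic function $\hat\mu$ is not constant on any set of positive Lebesgue measure.
\end{itemize}

By standard estimates, (A1) holds for irreducible centred walks of finite variance. It also holds for irreducible walks on $\Z$ in the domain of normal attraction of a strictly stable law of index $\alpha\ge1$. Analyticity gives (A2) if $\mu$ has an exponential moment, or if $d=1$ and $\mu(x)$ is proportional to $|x|^{-1-\alpha}$ for $x\ne0$.

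\begin{theorem}\label{main}
Assume \textup{(A1)} and \textup{(A2)}. There is a Borel map $\mathcal A$ such that
\[
\PP\bigl(\mathcal A(Y_0,Y_1,\ldots)\sim\xi\bigr)=1.
\]
In particular, an i.i.d.\ two-colour scenery on $\Z^2$ can be reconstructed, up to an isometry of the lattice, from the colours seen by simple random walk.
\end{theorem}

\begin{corollary}\label{real}
Assume \textup{(A1)} and \textup{(A2)}, and let $\xi$ be any non-degenerate real-valued i.i.d.\ scenery. Then $\xi$ can be reconstructed from one path of $\{\Xi(n);n\ge0\}$.
\end{corollary}

Some assumption beyond recurrence is necessary.

\begin{theorem}\label{counter}
For every $\delta>0$, there is a symmetric irreducible recurrent walk on $\Z$, whose steps have entropy less than $\delta$, with the following property. For every finite colour distribution as above, for $Y_t=\xi(S_t)$ and for every Borel map $\mathcal A$, one has $\PP(\mathcal A(Y_0,Y_1,\ldots)\sim\xi)=0$.
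\end{theorem}

\begin{remarks}
(1) Thus Questions 6 and 7 have a negative answer for general walks. For walks with an exponential moment, and in particular for the bounded steps of LMM, the answer is positive and no entropy condition is needed.

(2) The map $\mathcal A$ depends on the law of the model, and we obtain no bound on the number of observations needed to recover a finite piece. We do not know whether (A2) can be dropped. Walks in random environment are not covered.
\end{remarks}

The earlier proofs recover the scenery piece by piece. We argue differently. Sections \ref{info} and \ref{loc} show that someone who knows the scenery can locate the walker up to a tight error. By recurrence, knowledge of the scenery does not help to predict the observations. Therefore the conditional law of the future observations, given the past ones, is a countable mixture of laws produced by translates of $\xi$. Two sceneries with the same observations give the same mixture. Section \ref{rec} turns this equality into an operator which intertwines the two sceneries, and Section \ref{rig} shows that such an operator comes from a symmetry. Theorem \ref{counter} is proved in Section \ref{ex}.

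We let $|x|$ be the maximum norm, $\Lambda(r):=\{x\in\Z^d:|x|\le r\}$ and $(\theta_x\eta)(y):=\eta(x+y)$. The walk and the observations are indexed by $t\in\Z$. We realize $Y_t$ as a function of $\xi(S_t)$ and of a noise variable, the noise variables being i.i.d.\ and independent of $(\xi,S)$. We often use that $\theta_{S_t}\xi$ is an i.i.d.\ scenery independent of the walk. Entropy and mutual information are denoted by $H$ and $I$. Constants $c,C>0$ depend only on the model and may change from line to line. Assumptions (A1) and (A2) are in force in Sections \ref{info}--\ref{rec}. They also hold for the reversed walk $\{S_{-t}\}$.

\section{The information contained in the observations}\label{info}

Put $\gamma:=d/\alpha\in[1/2,1]$. Fix $K\ge1$ such that $r_n:=Kn^{1/\alpha}$ satisfies $\PP(|S_n|\le r_n)\ge3/4$ for all $n$. Let $U$ be uniform on $\Lambda(r_n)$ and independent of everything else, and set
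\[
\eta_n:=(\theta_U\xi)|_{\Lambda(3r_n)},\qquad w_n:=(Y_0,\ldots,Y_{n-1}),\qquad a(n):=I(\eta_n;w_n).
\]
This section leads to Proposition \ref{growth}, which says that $a(n)$ grows at least like a power of $n$ along a geometric sequence. The main step is to show that $a(n)\to\infty$. For this we correlate polynomials in the observations with polynomials in the scenery. Degree two suffices if $\gamma<1$, and we use degree four if $\gamma=1$. Polynomial statistics play a similar role for directed polymers in Lacoin (2010).

We use the following consequence of Jensen's inequality, valid for discrete random variables $\eta$ and $w$:
\begin{equation}\label{DV}
\mbox{if }\E e^{\Phi(\eta,v)}\le1\mbox{ for every possible value $v$ of $w$, then }I(\eta;w)\ge\E\Phi(\eta,w).
\end{equation}

\subsection{The variance of two polynomial statistics}

Choose $h:\mathcal Y\to\mathbb R$ such that $\zeta(x):=\sum_a\kappa(\xi(x),a)h(a)$ has mean zero and variance one, and put $y_t:=h(Y_t)$. Given $S$, the families
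\begin{equation}\label{fam}
\bigl(\zeta(x),\ (y_t)_{t:S_t=x}\bigr),\qquad x\in\Z^d,
\end{equation}
are independent. Their members are bounded and centred, and the product of two different members of one family has mean one.

A \emph{$\sigma$-pair} is a pair of times $p=(s,s')$ with $\sigma\le s'-s<2\sigma$. It starts at $s$ and ends at $s'$. We put $S_p:=\{S_s,S_{s'}\}$ and
\[
u_p:=y_sy_{s'}-\1_{\{S_s=S_{s'}\}},\qquad e_p:=\1_{\{S_s=S_{s'}\}}-\PP(S_s=S_{s'}).
\]
Let $u^\sigma_s$ and $e^\sigma_s$ be the sums of these variables over the $\sigma$-pairs starting at $s$. Then $f_s^\sigma:=u_s^\sigma+e_s^\sigma$ is a function of the observations. From (\ref{fam}) we obtain
\begin{equation}\label{cov}
\E[u_p|S]=0\qquad\mbox{and}\qquad |c(p,q)|\le C\1_{\{S_p=S_q\}},\quad\mbox{where } c(p,q):=\E[u_pu_q|S].
\end{equation}
Indeed, if $S_p\neq S_q$, then either these sets are disjoint or some site is read by exactly one of the four factors.

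Let $t_0\le t_1\le\cdots\le t_k$, and let $B_1,\ldots,B_k$ be sets of at most two sites, determined by the walk up to time $t_0$. The Markov property and (A1) give
\begin{equation}\label{markov}
\PP(S_{t_i}\in B_i\mbox{ for }1\le i\le k)\le\prod_{i=1}^kC(1+t_i-t_{i-1})^{-\gamma}.
\end{equation}
For $\gamma=1$ and $m\ge2$, summation yields
\begin{equation}\label{kac}
\E\bigl[\operatorname{card}\{t\in[s,s+m]:S_t=S_s\}^k\bigr]\le k!\,(C\log m)^k.
\end{equation}
Both bounds also hold in reversed time.

\begin{lemma}\label{var2}
Let $\gamma<1$ and $F:=\sum_{0\le s<n/2}f^\sigma_s$. Then $\Var F\le C(n\sigma)^{2-\gamma}$ when $n$ is large enough in terms of $\sigma$.
\end{lemma}

\begin{proof}
Each $e^\sigma_s$ depends on at most $2\sigma$ consecutive steps, so their sum has variance $\mathrm O_\sigma(n)$. By (\ref{cov}), the sum of the $u_s^\sigma$ has variance at most $C\sum_{p,q}\PP(S_p=S_q)$. Pairs with overlapping time intervals contribute $\mathrm O_\sigma(n)$. For each of the at most $n\sigma$ choices of $p$, the later pairs $q$ contribute at most $Cn^{1-\gamma}\sigma^{1-\gamma}$, by (\ref{markov}).
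\end{proof}

\begin{lemma}\label{count}
Let $\gamma=1$, $m\ge\sigma\ge2$ and $p=(s,s')$ with $0<s'-s<2\sigma$. Let $N$ be the number of $\sigma$-pairs $q$ which start in $[s-m,s+m]$ and satisfy $S_q=S_p$. Then
\[
\|N\|_2\le C(\log^2\sigma+\log m).
\]
\end{lemma}

\begin{proof}
Let $N^+$ count those $q$ which start at or after $s'$. We expand $\E(N^+)^2$ as a sum over two such pairs and use (\ref{markov}). If their time intervals are disjoint, the two starting times each contribute $C\log m$ and the two lengths each contribute $C$. If they overlap, order the four times. The three gaps are at most $4\sigma$, and one of them is at least $\sigma/3$. This gap contributes $C$, so the total is at most $C\log m\log^2\sigma$. Hence $N^+$ satisfies the stated bound.

The pairs ending at or before $s$ are treated by time reversal. All remaining pairs have both times in $[s-2\sigma,s+4\sigma]$. Their number is at most the square of the number of visits to $S_p$ in this interval. By (\ref{kac}), applied in both directions from $s$ and from $s'$, that square has $L^2$-norm at most $C\log^2\sigma$.
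\end{proof}

\begin{lemma}\label{var4}
Let $\gamma=1$, and let the integers $\sigma,\rho,\tau$ and $J:=\log\tau$ satisfy
\begin{equation}\label{range}
(\log n)^{1/2}\le J\le(\log n)^{3/4},\qquad 2\le\sigma\le\rho\le e^{\sqrt J}.
\end{equation}
Put $\mathcal T:=\{(s,t):0\le s<n/2,\ \tau\le t-s<2\tau\}$ and $F:=\sum_{(s,t)\in\mathcal T}f_s^\sigma f_t^\rho$. Then, for large $n$,
\[
\Var F\le Cn\sigma\rho\tau J^2.
\]
\end{lemma}

\begin{proof}
For large $n$, we have $\rho^4J^{12}\le\tau\le n/10$ and $\log n\le J^2$. We split
\[
F=\sum_{\mathcal T}f_s^\sigma e_t^\rho+\sum_{\mathcal T}e_s^\sigma u_t^\rho+X,\qquad X:=\sum_{\mathcal T}u_s^\sigma u_t^\rho.
\]

\emph{The first two sums.} By (\ref{markov}), $\E(e_s^\sigma)^2\le C\log\sigma\le CJ$. Let $I$ be an interval of at most $\tau$ times. Then $\sum_{s\in I}e_s^\sigma$ has second moment at most $C\tau\sigma J$. So does $\sum_{s\in I}u_s^\sigma$, by (\ref{cov}) and Lemma \ref{count}. The same bounds hold with $\rho$ in place of $\sigma$.

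Write the first sum as $\sum_tH_te_t^\rho$. The variable $H_t$ depends on the scenery, the noise and the steps up to time $t$. The centred variable $e_t^\rho$ depends on the next $2\rho$ steps. Hence the two factors are independent, and terms with $|t-t'|\ge2\rho$ are orthogonal. The second moment is at most $C\rho n\cdot\tau\sigma J\cdot J$.

Write the second sum as $\sum_se_s^\sigma H'_s$. Let $\mathcal G_s$ be generated by $\theta_{S_s}\xi$, the noise and the steps after time $s$. These $\sigma$-fields decrease in $s$. The variable $H'_s$ is $\mathcal G_{s+2\sigma}$-measurable, while $e_s^\sigma$ is $\mathcal G_s$-measurable and independent of $\mathcal G_{s+2\sigma}$. So terms with $|s-s'|\ge2\sigma$ are orthogonal, and the second moment is at most $C\sigma n\cdot J\cdot\tau\rho J$.

\emph{The conditional mean of $X$.} We have $X=\sum_{(p,q)\in\mathcal Q}u_pu_q$, where $\mathcal Q$ consists of the couples of a $\sigma$-pair and a $\rho$-pair with starting times in $\mathcal T$. Thus $\E[X|S]=\sum_sW_s$, where $W_s$ is the sum of $c(p,q)$ over the couples in which $p$ starts at $s$. The variable $W_s$ depends only on the steps in $(s,s+3\tau]$. Lemma \ref{count}, applied with $\rho$, gives $\|W_s\|_2\le C\sigma J$. Therefore $\Var\E[X|S]\le Cn\tau\sigma^2J^2$, which suffices since $\sigma\le\rho$.

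\emph{The conditional variance of $X$.} Given $S$, the covariance of $u_pu_q$ and $u_{p'}u_{q'}$ equals
\[
c(p,p')c(q,q')+c(p,q')c(q,p')+\operatorname{cum}(u_p,u_q,u_{p'},u_{q'}),
\]
where the last term is the conditional fourth cumulant. We sum over $\mathcal Q\times\mathcal Q$. The first term gives the squared norm of $\sum_{\mathcal Q}u_p\otimes u_q$ in the tensor square of $L^2(\PP(\cdot|S))$. The second gives the inner product of this tensor with its transpose, which is no larger. By (\ref{cov}), their expected contribution is at most
\[
C\sum_{(p,q)\in\mathcal Q}\ \sum_{(p',q')\in\mathcal Q}\PP(S_{p'}=S_p,\ S_{q'}=S_q).
\]
Fix one of the at most $n\sigma\rho\tau$ couples $(p,q)$. If the time span of $(p',q')$ overlaps that of $(p,q)$, then corresponding starting times differ by at most $5\tau$. By Lemma \ref{count} and the Cauchy--Schwarz inequality, these terms add up to at most $CJ^2$. For the couples which lie entirely later we use (\ref{markov}). The first time contributes $C\log n$. The three following gaps lie in $[\sigma,2\sigma]$, $[\tau/2,2\tau]$ and $[\rho,2\rho]$, and each contributes $C$. These terms therefore also add up to at most $CJ^2$. Earlier couples are covered by symmetry of the double sum.

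The cumulant is bounded. It vanishes unless the sets $S_p,S_q,S_{p'},S_{q'}$ can be ordered so that each one after the first meets an earlier one. Let $L$ be the largest number of visits to a site during $[0,n]$. There are at most $Cn\rho(\rho L)^3$ such quadruples. Summing (\ref{kac}) over $s\le n$ with $k=\lceil\log n\rceil$ gives $\E L^3\le C\log^6n\le CJ^{12}$. So the cumulants contribute at most $Cn\rho^4J^{12}\le Cn\tau$.
\end{proof}

\subsection{The growth of the information}

\begin{lemma}\label{infty}
One has $a(n)\to\infty$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix a large integer $b$, and call $b,b^2,\ldots$ \emph{scales}. The annuli $A_\sigma:=\Lambda(r_{2\sigma})\setminus\Lambda(r_{2\sigma/b})$ belonging to different scales are disjoint. By (A1), we can choose $b$ so that
\begin{equation}\label{ann}
\PP(S_t\in A_\sigma)\ge3/4-Cb^{-\gamma}\ge1/2\qquad\mbox{for }\sigma/2\le t\le2\sigma.
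\end{equation}
If $\gamma<1$, fix $D$, let $i=\sigma$ run through the first $D$ scales, and put $\beta_i:=1$ and
\[
Z_i:=\{(x_1,x_2):x_1\in\Lambda(2r_n),\ x_2-x_1\in A_\sigma\}.
\]
If $\gamma=1$, let $i=(\sigma,\rho,\tau)$ run through the triples of scales satisfying (\ref{range}), and put $\beta_i:=1/J$ and
\[
Z_i:=\{(x_1,\ldots,x_4):x_1\in\Lambda(2r_n),\ x_2-x_1\in A_\sigma,\ x_3-x_2\in A_\tau,\ x_4-x_3\in A_\rho\}.
\]
Let $n$ be large. The sets $Z_i$ are disjoint. Every tuple consists of distinct sites of $\Lambda(3r_n)$, and all tuples have diameter at most some integer $\ell=n^{\mathrm o(1)}$. The variables
\[
V_i:=|Z_i|^{-1/2}\sum_{x\in Z_i}\prod_l\zeta(U+x_l)
\]
are centred functions of $\eta_n$. Let $F_i$ be the statistic of Lemma \ref{var2} or \ref{var4}, centred and divided by the square root of the variance bound given there. It is a function of $w_n$ with $\E F_i^2\le1$.

\emph{Claim} 1. One has $\E[F_iV_i]\ge c\beta_i$.

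Expand the unnormalized statistic $F$ into monomials in the $y_t$, and condition on $(S,U)$. By (\ref{fam}), monomials of less than full degree are orthogonal to $V_i$. A monomial $\prod_ly_{t_l}$ of full degree has non-negative covariance with $V_i$. This covariance is at least $|Z_i|^{-1/2}$ if $(S_{t_l}-U)_l\in Z_i$, an event of probability at least $3/32$ by (\ref{ann}). For $\gamma<1$, there are at least $n\sigma/2$ such monomials, and $|Z_i|\le C(n\sigma)^\gamma$. For $\gamma=1$, there are at least $n\sigma\rho\tau/2$, and $|Z_i|\le Cn\sigma\rho\tau$. The claim follows on normalizing.

\emph{Claim} 2. If $\max_i|\lambda_i|\le n^{1/8}$, then $\log\E\exp(\sum_i\lambda_iV_i)\le96\sum_i\lambda_i^2$.

Tile $\Z^d$ by cubes $B$ of side $2\ell+1$, and let $W_B$ be the part of $\sum_i\lambda_iV_i$ with $x_1\in B$. The cubes fall into $2^d$ classes, within each of which the $W_B$ are independent. There are $n^{\mathrm o(1)}$ indices and $|Z_i|\ge cn^{1/2}$, so $|W_B|\le n^{-1/8+\mathrm o(1)}\le2^{-d}$. Products of $\zeta$ over different sets of sites are orthonormal, and each set has at most $24$ orderings. Hence $\sum_B\E W_B^2\le24\sum_i\lambda_i^2$. Now apply H\"older's inequality to the classes, and use $\E e^W\le\exp(\E W^2)$ for centred $W$ with $|W|\le1$.

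Claim 2 implies $\|V_i\|_4\le C$. Thus replacing $F_i$ by $\bar F_i:=F_i\1_{\{|F_i|\le n^{1/8}\}}$ changes $\E[F_iV_i]$ by at most $Cn^{-1/16}$, and Claim 1 remains true. Take $\lambda_i:=\delta\beta_i\bar F_i$ with a small constant $\delta$. By (\ref{DV}),
\[
a(n)\ge\E\Bigl[\sum_i\lambda_iV_i-96\sum_i\lambda_i^2\Bigr]\ge c\sum_i\beta_i^2.
\]
For $\gamma<1$, the right-hand side is $cD$, and $D$ is arbitrary. For $\gamma=1$, each $\tau$ admits at least $cJ$ choices of $(\sigma,\rho)$, and $J$ runs through the multiples of $\log b$ allowed by (\ref{range}). Thus $a(n)\ge c\sum_J1/J\ge c\log\log n$.
\end{proof}

The next argument passes to larger scales, in the spirit of Kalikow (1982). Define
\[
\varphi_n(\eta,w):=\log\frac{\PP(\eta_n=\eta\mid w_n=w)}{\PP(\eta_n=\eta)},
\]
with the value $-\infty$ if $\PP(w_n=w)=0$. Then $\E\varphi_n(\eta_n,w_n)=a(n)$ and
\begin{equation}\label{one}
\E e^{\varphi_n(\eta_n,w)}\le1\qquad\mbox{for every fixed }w.
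\end{equation}
For a time $t\ge0$ and a new independent variable $U_t$, uniform on $\Lambda(r_n)$, the \emph{block at $t$} is
\[
(\eta^t,w^t):=\bigl((\theta_{S_t+U_t}\xi)|_{\Lambda(3r_n)},\ (Y_t,\ldots,Y_{t+n-1})\bigr).
\]
It has the law of $(\eta_n,w_n)$ and is independent of the steps up to time $t$.

\begin{proposition}\label{growth}
There are integers $n_0,N_0\ge2$ such that $n_k:=N_0^kn_0$ satisfies $a(n_k)\ge2^k$ for all $k$.
\end{proposition}

\begin{proof}
By Lemma \ref{infty}, it suffices to find $N_0$ and $C_1$ with $a(N_0n)\ge4a(n)-C_1$ for all $n$. Let $N_0$ be a large multiple of $8$ and $m:=N_0n$. Let $U$ be the variable in the definition of $\eta_m$. Consider the blocks of length $n$ at the times $t_j:=jm/8$, $0\le j\le7$, and put $z_j:=S_{t_j}+U_{t_j}-U$. Let $\mathcal J$ be the set of $j$ such that
\[
|S_{t_j}|\le r_m\qquad\mbox{and}\qquad|S_{t_j}-S_{t_i}|>8r_n\quad\mbox{for all }i<j.
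\]
For large $N_0$, we have $\PP(j\in\mathcal J)\ge3/4-CN_0^{-\gamma}\ge1/2$. The boxes $z_j+\Lambda(3r_n)$, $j\in\mathcal J$, are disjoint subsets of $\Lambda(3r_m)$, and $\eta^{t_j}$ is the part of $\eta_m$ in the $j$th box. By (\ref{DV}) and (\ref{one}),
\[
I\bigl(\eta_m;(w_m,z,\mathcal J)\bigr)\ge\E\sum_{j\in\mathcal J}\varphi_n(\eta^{t_j},w^{t_j})=a(n)\,\E|\mathcal J|\ge4a(n).
\]
By the chain rule, the left-hand side is at most
\[
a(m)+H(z)-H(z\mid\xi,U,S,Y)+8\log2\le a(m)+\sum_{j=0}^7\bigl(H(z_j)-\log|\Lambda(r_n)|\bigr)+8\log2.
\]
Finally, the Gibbs inequality and (A1) give
\[
H(z_j)\le\log\sum_xe^{-|x/r_n|^{1/2}}+\E|z_j/r_n|^{1/2}\le\log|\Lambda(r_n)|+C(N_0).\qedhere
\]
\end{proof}

\section{The position of the walk and the prediction of the observations}\label{loc}

The aim of this section is Proposition \ref{pred}, which describes the conditional law of $Y^+:=(Y_0,Y_1,\ldots)$ given $Y^-:=(Y_{-1},Y_{-2},\ldots)$. We first construct a test which accepts the true scenery but few of its translates.

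\begin{proposition}\label{test}
For every $\varepsilon>0$, there is a Borel set $\mathcal B$ of pairs $(\eta,y)\in\mathcal C^{\Z^d}\times\mathcal Y^{\mathbb N_0}$, not depending on the coordinate $y_0$, with
\[
\PP\bigl((\xi,Y^+)\in\mathcal B\bigr)>1-\varepsilon\qquad\mbox{and}\qquad\sum_{x\in\Z^d}\PP\bigl((\theta_x\xi,Y^+)\in\mathcal B\bigr)<\infty.
\]
\end{proposition}

\begin{proof}
Let $k$ be large and $n:=n_k$, so that $a(n)\ge n^c$. Put $t_j:=jn^{64}$ for $1\le j\le n^3$, and $R:=n^{205}$. Let $\mathcal B_k$ be the set of $(\eta,y)$ for which there are disjoint boxes $z_j+\Lambda(3r_n)\subset\Lambda(R)$ with
\[
\sum_{j=1}^{n^3}\varphi_n\bigl((\theta_{z_j}\eta)|_{\Lambda(3r_n)},(y_{t_j},\ldots,y_{t_j+n-1})\bigr)\ge n^3a(n)/2.
\]
By (\ref{one}) and a union bound, every fixed sequence $y$ satisfies
\begin{equation}\label{null}
\PP\bigl((\xi,y)\in\mathcal B_k\bigr)\le|\Lambda(R)|^{n^3}e^{-n^3a(n)/2}\le e^{-n}.
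\end{equation}

Assumption (A1) implies $\sup_x\PP(S_t=x)\le Ct^{-1/2}$ and
\begin{equation}\label{tail}
\sum_{0\le t\le m}\PP(|S_t|>r)\le Cm^{3/2}r^{-1/2}.
\end{equation}
So, with probability at least $1-C/n$, the following hold for all $i\ne j$ and $0\le t\le n$:
\[
|S_{t_j+t}-S_{t_j}|\le n^{12},\qquad|S_{t_j}-S_{t_i}|>2n^{12},\qquad|S_{t_j}|\le n^{204}.
\]
On this event, the blocks at the times $t_j$ use disjoint parts of the scenery. Their conditional law given the walk is then unchanged if each block is given its own independent scenery. After this replacement the blocks are i.i.d. Since $\varphi_n\le Cn$ and $\E e^{-\varphi_n(\eta_n,w_n)}\le1$, the second moment of $\varphi_n(\eta_n,w_n)$ is at most $Cn^2$. We take $z_j:=S_{t_j}+U_{t_j}$, and Chebyshev's inequality gives
\[
\PP\bigl((\xi,Y^+)\notin\mathcal B_k\bigr)\le C/n_k.
\]

If the walk avoids $x+\Lambda(R)$ during $[0,2n^{67}]$, the scenery in that box is conditionally independent of the observations used by $\mathcal B_k$. Hence (\ref{null}) gives
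\[
\PP\bigl((\theta_x\xi,Y^+)\in\mathcal B_k\bigr)\le e^{-n}+\sum_{0\le t\le2n^{67}}\PP(|S_t-x|\le R).
\]
By (\ref{tail}), the sum of this bound over $n_k^{1100}<|x|\le n_{k+1}^{1100}$ is at most $C/n_k$. The set $\mathcal B:=\bigcap_{k\ge k_0}\mathcal B_k$ therefore has both properties when $k_0$ is large.
\end{proof}

Let $Q_\eta$ be the law of $Y^+$ in the fixed scenery $\eta$, and let $\nu_\eta:=\sum_xQ_{\theta_x\eta}$.

\begin{corollary}\label{sigma}
The measure $\nu_\xi$ is almost surely $\sigma$-finite.
\end{corollary}

\begin{proof}
Let $\mathcal B_\eta$ be the section of $\mathcal B$ at $\eta$. By translation invariance,
\[
\E\nu_\xi(\mathcal B_\xi)=\sum_x\PP\bigl((\theta_{-x}\xi,Y^+)\in\mathcal B\bigr)<\infty.
\]
Taking $\varepsilon=1/j$ for all $j$, we see that $Q_\xi$ is almost surely carried by countably many sets of finite $\nu_\xi$-measure. The same holds for every $Q_{\theta_x\xi}$, because $\nu_{\theta_x\xi}=\nu_\xi$.
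\end{proof}

Let $M(Y^-,\cdot)$ be the conditional law of $Y^+$ given $Y^-$. The entropy argument in the next proof is familiar from filtering theory; see Rebeschini and van Handel (2015).

\begin{proposition}\label{pred}
The pair $(\xi,Y^-)$ can be coupled with a random probability vector $\pi$ on $\Z^d$ and a random site $Z$ so that:
\begin{itemize}
\item[\textup{(i)}] $Z$ has conditional law $\pi$ given $(\xi,Y^-,\pi)$;
\item[\textup{(ii)}] $(\theta_Z\xi,Y^-)$ has the same law as $(\xi,Y^-)$;
\item[\textup{(iii)}] $M(Y^-,\cdot)=\sum_x\pi(x)Q_{\theta_x\xi}$ almost surely.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal H_n$ be generated by $\theta_{S_{-n}}\xi$ and $Y^-$. Using independent randomness, draw $\Delta$ from the conditional law of $-S_{-n}$ given $\mathcal H_n$. Put $Z_n:=S_{-n}+\Delta$, and let $\pi_n$ be its conditional law given $(\xi,S,Y^-)$. Then $(\pi_n,Z_n)$ satisfies (i) and (ii), and the Markov property gives
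\begin{equation}\label{filter}
\sum_x\pi_n(x)Q_{\theta_x\xi}=\PP(Y^+\in\cdot\mid\mathcal H_n)=\PP(Y^+\in\cdot\mid\theta_{S_{-n}}\xi,Y_{-n},\ldots,Y_{-1}).
\end{equation}
Apply Proposition \ref{test} to the reversed walk, omitting the unused coordinate $y_0$. By (ii),
\[
\PP(|Z_n|>r)\le\varepsilon+\sum_{|x|>r}\PP\bigl((\theta_x\xi,Y^-)\in\mathcal B\bigr).
\]
Hence $\{Z_n\}$ is tight. By (i), $\{\pi_n\}$ is tight in $\ell^1(\Z^d)$.

Given $S$, the first $n$ observations depend on the scenery only at the visited sites. By recurrence,
\[
\sum_{t=0}^{n-1}I(\xi;Y_t\mid Y_0,\ldots,Y_{t-1})=I(\xi;w_n)\le\log|\mathcal C|\;\E\operatorname{card}\{S_0,\ldots,S_{n-1}\}=\mathrm o(n).
\]
So there is a subsequence along which $I(\xi;(Y_n,\ldots,Y_{n+m})\mid w_n)\to0$ for every $m$. We shift time by $n$ and use Pinsker's inequality. For every cylinder set $B$, the value of (\ref{filter}) at $B$ then differs from $\PP(Y^+\in B\mid Y_{-n},\ldots,Y_{-1})$ by a quantity tending to zero in $L^1$. By martingale convergence,
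\[
\sum_x\pi_n(x)Q_{\theta_x\xi}(B)\longrightarrow M(Y^-,B)\qquad\mbox{in }L^1.
\]
Along a further subsequence, $(\xi,Y^-,(M(Y^-,B))_B,\pi_n,Z_n)$ converges in distribution. The joint law of the first three entries does not depend on $n$, and $(\eta,\pi)\mapsto\sum_x\pi(x)Q_{\theta_x\eta}(B)$ is continuous. Thus the limit satisfies (iii). Properties (i) and (ii) pass to the limit by testing against bounded continuous functions.
\end{proof}

\section{The rigidity of typical sceneries}\label{rig}

Let $P$ be the operator on $\ell^2=\ell^2(\Z^d)$ with matrix $P(x,y)=\mu(y-x)$. We say that a bounded operator $T$ \emph{intertwines} the sceneries $\eta$ and $\eta'$ if it commutes with $P$ and $P^*$ and if
\[
T(x,y)=0\qquad\mbox{whenever }\eta(x)\ne\eta'(y).
\]
We show in Proposition \ref{rigid} that, outside one null set of sceneries, a non-zero such operator forces $\eta\sim\eta'$. Note that $G$ is finite, since it permutes the finite set $\{\mu\ge\delta\}$, which spans $\mathbb R^d$ for small $\delta$.

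Let $D_\xi$ be multiplication by $\zeta$. Let $\mathcal N$ be the von Neumann algebra generated by $P$ and $D_\xi$ on the space of square-integrable $\ell^2$-valued functions of $\xi$. Its elements are essentially bounded random operators $X(\xi)$ which are covariant, meaning that $X(\theta_z\xi)(x,y)=X(\xi)(x+z,y+z)$. The covariant operators carry the trace $\E X(0,0)$ and the norm $\|X\|_2^2:=\sum_z\E|X(0,z)|^2$. On bounded sets, convergence in this norm implies strong convergence.

The first lemma is a version of a known property of mixing actions; compare Popa (2006), Section 3.

\begin{lemma}\label{average}
If $X\in\mathcal N$, then the convolution operator $\E X$ belongs to $\mathcal N$.
\end{lemma}

\begin{proof}
By (A2), the torus $\T^d$ has a finite partition into preimages under $\hat\mu$ of Borel sets, with normalized measures $m_i\le\varepsilon$. The corresponding Fourier projections $E_i$ belong to $\mathcal N$. The map $\Psi_\varepsilon(X):=\sum_iE_iXE_i$ fixes convolution operators. It is a contraction both for the operator norm and for $\|\cdot\|_2$.

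Consider $X(x,y)=\psi(\theta_x\xi)\1_{\{y=x+z\}}$, where $\psi$ is real, centred and depends on finitely many sites. Since $|E_i(0,x)|\le m_i$,
\[
\|\Psi_\varepsilon(X)\|_2^2=\sum_i\sum_x|E_i(0,x)|^2\,\E[\psi(\xi)\psi(\theta_x\xi)]\le C(\psi)\sum_im_i^2\le C(\psi)\varepsilon.
\]
Linear combinations of these operators are $\|\cdot\|_2$-dense among the covariant operators with zero expectation. Hence $\Psi_\varepsilon(X)\to\E X$ strongly as $\varepsilon\to0$, for every $X\in\mathcal N$.
\end{proof}

The group $G$ acts on $\T^d$ by $k\mapsto g^{\mathsf T}k$. The action is free on the invariant set $\T_0$ of those $k$ for which $x\mapsto e^{ik\cdot x}$ is injective on $\Z^d$. This set has full measure. The next proof uses two classical devices of Schur; see Wielandt (1964), Chapter IV.

\begin{lemma}\label{schur}
Every bounded $G$-invariant Fourier multiplier belongs to $\mathcal N$.
\end{lemma}

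\begin{proof}
For $f\in\ell^1$, let $[f]$ be the operator with matrix $f(y-x)$, and let $\mathcal K:=\{f\in\ell^1:[f]\in\mathcal N\}$. This closed subspace of $\ell^1$ contains $\delta_0$ and $\mu$ and is stable under convolution. The algebra $\mathcal N$ is self-adjoint and its generators are real. So $\mathcal K$ is also stable under the reflection $\check f(x):=f(-x)$.

Let $f_1,f_2,f_3\in\mathcal K$ vanish at $0$. If consecutive points among $x_0,x_1,x_2,x_3$ are different, then $\E\prod_l\zeta(x_l)=\1_{\{x_0=x_2,\,x_1=x_3\}}$. Consequently,
\[
\E\bigl(D_\xi[f_1]D_\xi[\check f_2]D_\xi[f_3]D_\xi\bigr)=[f_1f_2f_3].
\]
By Lemma \ref{average}, and since $\delta_0\in\mathcal K$, the pointwise product of any three elements of $\mathcal K$ lies in $\mathcal K$.

Let $\mathcal F$ be the family of finite sets $F$ with $\1_F\in\mathcal K$. If $f\in\mathcal K$ is non-negative and non-zero, the odd powers of $f/\max f$ converge in $\ell^1$ to the indicator of the highest level set. Subtracting this level and repeating, we find $\{f=c\}\in\mathcal F$ for all $c>0$. Thus $\mathcal F$ contains these level sets of $\mu$, and it is stable under intersections, unions and sums $F+F'$. By irreducibility, it covers $\Z^d$.

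Write $jF:=\{jx:x\in F\}$. For a prime $p$, the $p$-fold convolution of $\1_F$ is congruent to $\1_{pF}$ modulo $p$. So $pF$ is a union of level sets of that convolution. Hence $F\in\mathcal F$ implies $jF\in\mathcal F$ for all $j\ge1$.

Put $\Gamma(k):=(\sum_{x\in F}e^{ik\cdot x})_{F\in\mathcal F}$, and suppose that $k,k'\in\T_0$ satisfy $\Gamma(k)=\Gamma(k')$. For $F\in\mathcal F$, the sets $\{e^{ik\cdot x}:x\in F\}$ and $\{e^{ik'\cdot x}:x\in F\}$ have the same power sums. By Newton's identities, they are equal. The equation $e^{ik'\cdot x}=e^{ik\cdot gx}$ therefore defines an automorphism $g$ of $\Z^d$ which preserves every $F\in\mathcal F$. It follows that $g\in G$ and $k'=g^{\mathsf T}k$.

For an invariant Borel set $B\subset\T_0$, the analytic sets $\Gamma(B)$ and $\Gamma(\T_0\setminus B)$ are thus disjoint. By Lusin's separation theorem, $\1_B$ is a Borel function of $\Gamma$ on $\T_0$. So this multiplier belongs to $\mathcal N$, and the lemma follows.
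\end{proof}

\begin{proposition}\label{rigid}
There is a Borel set $\Omega_0$ with $\PP(\xi\in\Omega_0)=1$ such that any two sceneries in $\Omega_0$ which are intertwined by a non-zero operator are equivalent.
\end{proposition}

\begin{proof}
Choose countably many projections which generate the algebra of $G$-invariant multipliers. By Lemma \ref{schur} and Kaplansky's density theorem, each is the strong limit of a bounded sequence of polynomials in $P$, $P^*$ and $D_\xi$. Along a subsequence, the convergence holds strongly on $\ell^2$ for almost every scenery. Let $\Omega_0$ be the set of $\eta$ for which all these convergences hold and for which
\begin{equation}\label{asym}
\eta(jv+z)\ne\eta(jv'+z')\qquad\mbox{for infinitely many }j\ge1
\end{equation}
whenever $v,v'\ne0$ and $(v,z)\ne(v',z')$. The set $\Omega_0$ has full measure.

Let $T\neq0$ intertwine $\eta,\eta'\in\Omega_0$. Then $W(\eta)T=TW(\eta')$ for each of the above polynomials $W$. Passing to the limit, we see that $T$ commutes with all $G$-invariant multipliers. A fundamental domain $\Theta\subset\T_0$ identifies $L^2(\T^d)$ with $L^2(\Theta;\mathbb C^G)$, and the invariant multipliers with $L^\infty(\Theta)$. Hence $T$ is a bounded matrix-valued function on $\Theta$. In other words, $\widehat{Tf}(k)=\sum_gm_g(k)\hat f(g^{\mathsf T}k)$ with bounded functions $m_g$. This means that
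\[
T(x,y)=\sum_{g\in G}u_g(x-gy)\qquad\mbox{with }u_g\in\ell^2.
\]
Choose $v\in\Z^d\setminus\{0\}$ such that the points $gv$ are distinct. Then $T(jgv+z,jv)\to u_g(z)$ as $j\to\infty$. So $u_g(z)\ne0$ implies that $\eta(jgv+z)=\eta'(jv)$ for all large $j$. By (\ref{asym}), this can happen for only one pair $(g,z)$. Therefore $T(x,y)$ is a non-zero multiple of $\1_{\{x=gy+z\}}$, and $\eta'(y)=\eta(gy+z)$ for all $y$.
\end{proof}

\section{The reconstruction}\label{rec}

We now prove Theorem \ref{main}. Let $(\xi',S')$ be a conditionally independent copy of $(\xi,S)$, given the two-sided sequence $Y$. Our task is to intertwine $\xi$ and $\xi'$.

For two sceneries $\eta$ and $\eta'$, define
\[
\mathcal V(\eta,\eta'):=\Bigl\{(v,v')\in\ell^1\oplus\ell^1:\sum_xv(x)Q_{\theta_x\eta}=\sum_xv'(x)Q_{\theta_x\eta'}\Bigr\}.
\]
Let $\Pi(\eta,\eta')$ be the orthogonal projection onto the closure of this space in $\ell^2\oplus\ell^2$. The defining relation is closed in $(\eta,\eta',v,v')$. So the set where a given vector has distance less than $c$ from $\mathcal V(\eta,\eta')$ is analytic, and $\Pi$ is universally measurable.

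Let $\tilde P:=P\oplus P$. For $a\in\mathcal Y$, let $\tilde D_a$ be multiplication by $\kappa(\eta(\cdot),a)$ on the first summand and by $\kappa(\eta'(\cdot),a)$ on the second. Restrict the two measures in the definition of $\mathcal V$ to $\{Y_0=a\}$ and shift time by one. This shows that $\mathcal V$ is invariant under $\tilde P^*\tilde D_a$. Summing over $a$, we see that it is invariant under $\tilde P^*$. For symmetric walks, $\Pi$ therefore commutes with $\tilde P$. The next two lemmas give this conclusion in general.

\begin{lemma}\label{invariance}
Let $\Phi(\eta,\eta')$ be bounded, measurable and invariant under translations of $\eta'$. Then $\E\Phi(\theta_x\xi,\xi')=\E\Phi(\xi,\xi')$ for all $x$.
\end{lemma}

\begin{proof}
The time shift preserves the law of $(\xi,S,Y)$, when the scenery and the walk are recentred at the walker, and it acts invertibly on $Y$. It therefore preserves the joint law of the two copies. So $(\theta_{S_t}\xi,\theta_{S'_t}\xi')$ has the law of $(\xi,\xi')$. Let $L_n(y)$ be the number of visits of $S$ to $y$ during $[0,n)$. Averaging over $t$ gives
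\[
\E\Phi(\xi,\xi')-\E\Phi(\theta_x\xi,\xi')=\frac1n\E\sum_y\bigl(L_n(y)-L_n(y-x)\bigr)\Phi(\theta_y\xi,\xi').
\]
Moreover,
\[
\sum_y|L_n(y)-L_n(y-x)|=2\sum_{t=0}^{n-1}\Bigl(1-\frac{L_n(S_t-x)}{L_n(S_t)}\Bigr)^+.
\]
Apply the ratio ergodic theorem for recurrent chains forward and backward from $t$. It shows that the quotient tends to one in probability as $\min(t,n-t)\to\infty$. Hence the last expression has expectation $\mathrm o(n)$.
\end{proof}

We need two facts on von Neumann algebras. The supremum of two finite projections is finite, and a finite algebra has a faithful centre-valued trace; see Kadison and Ringrose (1986), Theorems 6.3.8 and 8.2.8.

\begin{lemma}\label{reduce}
The projection $\Pi(\xi,\xi')$ almost surely commutes with $\tilde P$.
\end{lemma}

\begin{proof}
Let $m$ be a mixture, with positive weights, of the laws of all the pairs $(\theta_x\xi,\theta_{x'}\xi')$. Let $\mathcal R$ be the von Neumann algebra of $m$-essentially bounded fields of operators on $\ell^2\oplus\ell^2$ satisfying
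\[
X(\theta_x\eta,\theta_{x'}\eta')=(\theta_x\oplus\theta_{x'})X(\eta,\eta')(\theta_x\oplus\theta_{x'})^{-1}\qquad\mbox{for all }x,x'.
\]
After a change on an invariant null set, this relation holds everywhere. The algebra contains $\Pi$, $\tilde P$ and the projections $E_1,E_2$ onto the two summands.

The matrix entries of $X\in E_1\mathcal RE_1$ are invariant under translations of $\eta'$. By Lemma \ref{invariance}, $\E|X(\xi,\xi')(x,y)|^2$ depends only on $y-x$. It follows that $X\mapsto\E X(\xi,\xi')(0,0)$ takes the same value on $X^*X$ and $XX^*$, and that this value is zero only for $X=0$. So $E_1\mathcal RE_1$ has a faithful finite trace, and $E_1$ is a finite projection. By symmetry, so is $E_2$. Thus $\mathcal R$ is finite.

Put $A:=\tilde P^*\Pi=\Pi\tilde P^*\Pi$ and $B:=\Pi\tilde P^*(1-\Pi)$. Since $\tilde P$ is normal, $BB^*=A^*A-AA^*$. The centre-valued trace of the right-hand side vanishes. Hence $B=0$.
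\end{proof}

\begin{proposition}\label{two}
Almost surely, $\xi'\sim\xi$.
\end{proposition}

\begin{proof}
By Lemma \ref{reduce}, $\tilde P^*(1-\Pi)\tilde D_a\Pi=(1-\Pi)\tilde P^*\tilde D_a\Pi=0$. The operator $\tilde P^*$ is injective by (A2), and $\tilde D_a$ is self-adjoint. So $\Pi$ commutes with every $\tilde D_a$. Since the rows of $\kappa$ are different, the upper right block $T$ of $\Pi$ intertwines $\xi$ and $\xi'$. By Proposition \ref{rigid}, it remains to show that $T\ne0$.

Proposition \ref{pred}(iii) applies to both $(\xi,Y^-)$ and $(\xi',Y^-)$. Almost surely, there are therefore probability vectors $\pi$ and $\pi'$ with
\[
\sum_x\pi(x)Q_{\theta_x\xi}=M(Y^-,\cdot)=\sum_x\pi'(x)Q_{\theta_x\xi'}.
\]
Thus $(\pi,\pi')\in\mathcal V$. By Corollary \ref{sigma}, there is a set $B$ with $M(Y^-,B)>0$ and $\nu_\xi(B)+\nu_{\xi'}(B)<\infty$. The functions $\beta(x):=Q_{\theta_x\xi}(B)$ and $\beta'(x):=Q_{\theta_x\xi'}(B)$ belong to $\ell^1\subset\ell^2$, and $(\beta,-\beta')$ is orthogonal to $\mathcal V$. If $T=0$, then $\Pi$ is block diagonal, so $(\pi,0)$ lies in the closure of $\mathcal V$. This contradicts $\sum_x\pi(x)\beta(x)=M(Y^-,B)>0$.
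\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We can generate $\xi'$ as a Borel function of $Y$ and of an independent uniform variable. By Proposition \ref{two} and Fubini's theorem, some fixed value of that variable gives a Borel map $\mathcal A_0$ with $\mathcal A_0(Y^-,Y^+)\sim\xi$ almost surely.

The conditional law of $Y^+$ given $(\xi,Y^-)$ is $Q_\xi$. Hence, almost surely, $\mathcal A_0(Y^-,y)\sim\xi$ for $Q_\xi$-almost every $y$. By Proposition \ref{pred}(i) and (ii), the same holds with $\theta_x\xi$ in place of $\xi$, for every $x$ with $\pi(x)>0$. Since $\theta_x\xi\sim\xi$, part (iii) shows that, almost surely,
\[
\mathcal A_0(Y^-,y)\sim\xi\qquad\mbox{for $M(Y^-,\cdot)$-almost every }y.
\]
Generate $y$ from $M(Y^-,\cdot)$ with another independent uniform variable, and fix its value by Fubini's theorem. This reconstructs $\xi$ from $Y^-$ alone. The reversed walk satisfies the same assumptions and has the same group $G$. Applying the result to it proves the theorem.
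\end{proof}

\begin{proof}[Proof of Corollary \ref{real}]
The path of $\Xi$ determines the sequence $\{\xi(S_t);t\ge0\}$. Take successively finer finite Borel partitions of $\mathbb R$ which separate points, the first having two cells of positive probability. Let $\xi_k(x)$ be the cell of the $k$th partition containing $\xi(x)$. Theorem \ref{main} produces $\xi_k\circ\phi_k$ for unknown maps $\phi_k$ of the form $y\mapsto gy+z$. By (\ref{asym}), the scenery $\xi_1$ is almost surely invariant under no such map except the identity. Comparing $\xi_1\circ\phi_k$ with $\xi_1\circ\phi_1$ thus determines $\phi_k^{-1}\circ\phi_1$. We obtain $\xi_k\circ\phi_1$ for all $k$, and hence $\xi\circ\phi_1$.
\end{proof}

\section{The counterexample}\label{ex}

To prove Theorem \ref{counter}, we use rare jumps which are so long that the scenery read before a jump cannot identify the place from which the jump was made.

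\begin{proof}[Proof of Theorem \ref{counter}]
Given $p_0,p_1,\ldots\in(0,1/4]$ with finite sum, put $M_k:=\lceil\exp(p_k^{-2/3})\rceil$. To generate a step, toss independent coins with success probabilities $p_k$. The \emph{level} of the step is the largest successful index. A step of level $k$ is uniform on $\{-M_k,\ldots,M_k\}$. If no coin succeeds, the level is $-1$ and the step is zero. This walk is symmetric and irreducible.

Let $\mu_k$ be the law of a step conditioned to have level less than $k$. It is symmetric, has finite support and depends only on $p_0,\ldots,p_{k-1}$. Let $v_k$ be its variance. For $k\ge1$, we can choose $p_k$ so small that
\[
p_k\le\frac{p_{k-1}}{k+1},\qquad v_kp_k^{1/5}\le\frac1k\qquad\mbox{and}\qquad\sum_{0\le t\le1/p_k}\mu_k^{*t}(0)\ge k.
\]
A step has level at least $k$ with probability between $p_k$ and $2p_k$. So the probability that no such step occurs up to time $1/p_k$ is bounded below. The expected number of visits to the origin is therefore at least $ck$ for every $k$, and the walk is recurrent. The entropy of a step is at most the entropy of the coins plus $\sum_kp_k\log(2M_k+1)$. This is at most $Cp_0^{1/3}$, which is less than $\delta$ for small $p_0$.

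Let $\tau\ge1$ be the time of the first step of level at least $k$. Let $E$ be the event that this level equals $k$ and that $|S_t|\le p_k^{-3/5}$ for $0\le t<\tau$. Given $\tau$, the earlier steps are i.i.d.\ with law $\mu_k$. Since $\E\tau\le1/p_k$, Kolmogorov's inequality gives
\[
\PP(E^c)\le2p_{k+1}/p_k+v_kp_k^{1/5}\le3/k.
\]
Condition on $\tau$, on the level of step $\tau$, on all other steps and on $\eta:=\theta_{S_\tau}\xi$. These data determine whether $E$ occurs, and they determine $Y_t$ for $t\ge\tau$. On $E$, the earlier observations have at most $|\mathcal C|^{2p_k^{-3/5}+1}$ possible values. So the same is true of $\mathcal A(Y^+)$.

On the other hand, $\eta$ is independent of the steps and their levels. On $E$, step $\tau$ is therefore still uniform on $2M_k+1$ points. Since $\eta$ is almost surely not periodic, $\xi=\theta_{-S_\tau}\eta$ is uniform on $2M_k+1$ different sceneries. It follows that
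\[
\PP\bigl(\mathcal A(Y^+)=\xi\bigr)\le\frac3k+|\mathcal C|^{2p_k^{-3/5}+1}\exp(-p_k^{-2/3})\longrightarrow0\qquad\mbox{as }k\to\infty.
\]
We apply this to the countably many maps obtained from $\mathcal A$ by translations and reflections, and conclude that $\PP(\mathcal A(Y^+)\sim\xi)=0$.
\end{proof}

\section*{References}
\begingroup\small\parindent0pt\parskip3pt

Benjamini, I. and Kesten, H. (1996). Distinguishing sceneries by observing the scenery along a random walk path. \emph{J. Anal. Math.} \textbf{69} 97--135.

Bolthausen, E. (1989). A central limit theorem for two-dimensional random walks in random sceneries. \emph{Ann. Probab.} \textbf{17} 108--115.

Castell, F., Guillotin-Plantard, N. and P\`ene, F. (2013). Limit theorems for one and two-dimensional random walks in random scenery. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{49} 506--528.

den Hollander, F. and Steif, J.E. (2006). Random walk in random scenery: A survey of some recent results. In \emph{Dynamics \& Stochastics. IMS Lecture Notes Monogr. Ser.} \textbf{48} 53--65.

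Franke, B. and Saigo, T. (2010). A self-similar process arising from a random walk with random environment in random scenery. \emph{Bernoulli} \textbf{16} 825--857.

Hart, A., Machado, F. and Matzinger, H. (2011). Information recovery from observations by a random walk having jump distribution with exponential tails. arXiv:1110.6853.

Kadison, R.V. and Ringrose, J.R. (1986). \emph{Fundamentals of the Theory of Operator Algebras, Vol. II}. Academic Press.

Kalikow, S.A. (1982). $T,T^{-1}$ transformation is not loosely Bernoulli. \emph{Ann. of Math.} \textbf{115} 393--409.

Kesten, H. and Spitzer, F. (1979). A limit theorem related to a new class of self-similar processes. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{50} 5--25.

Lacoin, H. (2010). New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} \textbf{294} 471--503.

Lember, J. and Matzinger, H. (2008). Information recovery from a randomly mixed up message-text. \emph{Electron. J. Probab.} \textbf{13} 396--466.

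Lindenstrauss, E. (1999). Indistinguishable sceneries. \emph{Random Structures Algorithms} \textbf{14} 71--86.

L\"owe, M. and Matzinger, H. (2002). Scenery reconstruction in two dimensions with many colors. \emph{Ann. Appl. Probab.} \textbf{12} 1322--1347.

L\"owe, M., Matzinger, H. and Merkl, F. (2004). Reconstructing a multicolor random scenery seen along a random walk path with bounded jumps. \emph{Electron. J. Probab.} \textbf{9} 436--507.

Matzinger, H. (2005). Reconstructing a two-color scenery by observing it along a simple random walk path. \emph{Ann. Appl. Probab.} \textbf{15} 778--819.

Matzinger, H., Popov, S. and Pachon, A. (2015). Reconstruction of a multidimensional scenery with a branching random walk. arXiv:1511.00973.

Matzinger, H. and Rolles, S.W.W. (2003). Reconstructing a random scenery observed with random errors along a random walk path. \emph{Probab. Theory Related Fields} \textbf{125} 539--577.

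Popa, S. (2006). Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} \textbf{165} 369--408.

Rebeschini, P. and van Handel, R. (2015). Phase transitions in nonlinear filtering. \emph{Electron. J. Probab.} \textbf{20}. arXiv:1401.6450.

Wielandt, H. (1964). \emph{Finite Permutation Groups}. Academic Press.

\endgroup
\end{document}
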